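\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{nb}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{exa}[theo]{Example}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}

\title[Contraction estimates for hard spheres]{Contraction estimates for hard spheres and the trend to equilibrium of heated granular gases}
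\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spatially homogeneous Boltzmann equation for inelastic hard spheres in a heat bath, in dimension three, has a unique steady state for every restitution coefficient $\alpha\in(0,1)$, and that all solutions converge to it exponentially fast. This was known for $\alpha$ close to $1$. The entropy is replaced by two inequalities for the collision operator. The first shows that the $\dot H^{-3}$ distance between two solutions with equal mass, momentum and energy decreases. In the elastic case this gives an analogue of Tanaka's theorem for hard spheres. The second is a contraction estimate for the energy distribution of isotropic solutions. It also yields exponential relaxation of isotropic solutions, for every $\alpha$, when the gas is driven by a linear Boltzmann operator.
\end{abstract}

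\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem and main result}

For a gas with elastic collisions, the approach to equilibrium is governed by the entropy. Bisi, Ca\~nizo and Lods \cite{BCL15} proved that the entropy dissipation of the linear Boltzmann operator controls the relative entropy linearly. They deduced that an elastic gas in contact with a bath of particles relaxes exponentially, whatever the strength of the coupling. When the collisions within the gas are inelastic, the steady state is not a Maxwellian and no $H$-theorem is known (see \cite{Vi06,GS15}). Their inequality is still a key tool \cite{CL16}, but it has to be combined with a perturbation of the elastic problem. Our purpose is to find functionals which are dissipated by hard-sphere collisions of \emph{any} inelasticity.

Let us describe the model. Given a restitution coefficient $\alpha\in[0,1]$, we write throughout
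\[
\beta=\frac{1+\alpha}{2},\qquad \delta=1-\beta=\frac{1-\alpha}{2}\in\Big[0,\frac12\Big].
\]
Two particles with velocities $v,v_*\in\R^3$ and relative velocity $q=v-v_*$, colliding along the direction $n\in\mathbb S^2$, leave with velocities
\begin{equation}\label{eq:coll}
v'=v-\beta(q\cdot n)n,\qquad v_*'=v_*+\beta(q\cdot n)n .
\end{equation}
The hard-sphere collision operator is defined by its weak form
\begin{equation}\label{eq:weak}
\begin{gathered}
\int_{\R^3}\Q_\alpha(f,f)\,\phi\d v=\frac12\iint_{\R^3\times\R^3} f(v)f(v_*)\,\Gamma_\phi(v,v_*)\d v\d v_*,\\
\Gamma_\phi(v,v_*)=\frac1{2\pi}\int_{\mathbb S^2}|q\cdot n|\big(\phi(v')+\phi(v_*')-\phi(v)-\phi(v_*)\big)\d n .
\end{gathered}
\end{equation}
It conserves mass and momentum, and it dissipates energy if $\alpha<1$, since $\Gamma_{|\cdot|^2}=-\beta\delta|q|^3$. We study the equation
\begin{equation}\label{eq:B}
\partial_tf=\Q_\alpha(f,f)+\mu\Delta f+\kappa\LL f,\qquad t>0,\ v\in\R^3,
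\end{equation}
with $\mu,\kappa\geq0$. The Laplacian models a \emph{heat bath}. The linear Boltzmann operator $\LL$ models a \emph{particle bath} with centred Maxwellian distribution $M$ of unit mass and temperature $\theta$:
\[
\int_{\R^3}\LL f\,\phi\d v=\frac1{2\pi}\iint_{\R^3\times\R^3}\int_{\mathbb S^2}|q\cdot n|\,f(v)M(v_*)\big(\phi(v-(q\cdot n)n)-\phi(v)\big)\d n\d v\d v_* .
\]

We denote by $L^1_k$ the space $L^1$ with weight $(1+|v|)^k$. It is immediate from \eqref{eq:weak} that
\begin{equation}\label{eq:Qcont}
\|\Q_\alpha(f,f)-\Q_\alpha(g,g)\|_{L^1_k}\leq C_k\|f+g\|_{L^1_{k+1}}\|f-g\|_{L^1_{k+1}} .
\end{equation}
By a \emph{solution} of \eqref{eq:B} we mean a family of probability densities, continuous from $(0,\infty)$ to $L^1_k$ for every $k$, such that
\begin{equation}\label{eq:Duh}
f(t)=e^{(t-s)\mu\Delta}f(s)+\int_s^te^{(t-s')\mu\Delta}\big(\Q_\alpha(f,f)+\kappa\LL f\big)(s')\d s',\qquad 0<s<t .
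\end{equation}
A \emph{steady state} is a solution which does not depend on time. When $\kappa=0$ the momentum is conserved, and a translation in $v$ makes it zero.

For $0<\alpha<1$, $\mu>0$ and $\kappa=0$, Gamba, Panferov and Villani \cite{GPV04} proved that every probability density in $L^1_3\cap L^2$ gives rise to a unique global solution, which is smooth and rapidly decaying for $t>0$. They also proved that there is a smooth, rapidly decaying steady state with zero momentum. Its uniqueness was left open. Mischler and Mouhot \cite{MM09a} obtained uniqueness and stability for $\alpha$ close to $1$; see \cite{AL13} for viscoelastic particles, also in a nearly elastic regime. For arbitrary $\alpha$ such results were available for Maxwell models, in which the collision rate does not depend on the relative speed \cite{BCT05,BC07}. Our main result settles the question for hard spheres.

\begin{theo}\label{main}
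Let $0<\alpha<1$, $\mu>0$ and $\kappa=0$. Equation \eqref{eq:B} has exactly one steady state $F$ with zero momentum, and $F$ is radially symmetric. There exist $C,\lambda>0$, depending only on $\alpha$ and $\mu$, such that every solution with zero momentum satisfies
\[
\|f(t)-F\|_{L^1}\leq Ce^{-\lambda t}\qquad\text{for all }t>0 .
\]
\end{theo}

For the particle bath, existence of a steady state was proved in \cite{BCarL08}. Uniqueness \cite{BCL11} and exponential convergence \cite{CL16} were proved for $\alpha$ close to $1$. We remove this restriction for isotropic (that is, radially symmetric) solutions. For a radial $h\in L^1_2$ with zero mass, set
\begin{equation}\label{eq:star}
H_h(E)=\int_{|v|^2>E}h\d v,\qquad \|h\|_*=\int_0^\infty|H_h(E)|\d E .
\end{equation}
Thus $\|f-g\|_*$ is the Kantorovich distance between the laws of $|v|^2$ under $f$ and $g$.

\begin{theo}\label{theo:bath}
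Let $\alpha\in[0,1]$ and $\mu,\kappa\geq0$. Any two isotropic solutions of \eqref{eq:B} satisfy
\[
\|f(t)-g(t)\|_*\leq\exp\Big(-\frac\kappa3\sqrt{\frac{8\theta}{\pi}}\,(t-s)\Big)\|f(s)-g(s)\|_*,\qquad0<s<t .
\]
In particular, for $\kappa>0$ there is at most one isotropic steady state, and such a state attracts all isotropic solutions at a rate independent of $\alpha$.
\end{theo}

\begin{nb}
Two related problems are not solved here. We do not treat anisotropic solutions when $\kappa>0$. We also do not prove uniqueness of the self-similar cooling state for $\mu=\kappa=0$, which is part of the Ernst--Brito conjecture \cite{EB02} and is known for $\alpha$ close to $1$ \cite{MM09b}.
\end{nb}

\subsection{Link to contractive metrics for the elastic equation}

For elastic Maxwell molecules, Tanaka \cite{Ta78} showed that the quadratic Wasserstein distance between two solutions is nonincreasing. Toscani and Villani \cite{TV99} proved the same for a Fourier-based distance. The results on inelastic Maxwell models quoted above are built on these two theorems. For hard spheres there are stability estimates on bounded time intervals \cite{FM09}, and uniform ones which use the convergence to equilibrium \cite{MM13,LM15}. To our knowledge, no distance was known to decrease along the hard-sphere flow.

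For $h\in L^1_3$ with
\begin{equation}\label{eq:zero}
\int_{\R^3}h\d v=0,\qquad\int_{\R^3}v\,h\d v=0,
\end{equation}
we consider
\begin{equation}\label{eq:NI}
\begin{aligned}
\N(h)&=\iint|v-w|^3h(v)h(w)\d v\d w=96\pi\|h\|_{\dot H^{-3}}^2,\\
\I(h)&=-\iint|v-w|\,h(v)h(w)\d v\d w=8\pi\|h\|_{\dot H^{-2}}^2 .
\end{aligned}
\end{equation}
Here $\|h\|^2_{\dot H^{-s}}=(2\pi)^{-3}\int|\hat h(\xi)|^2|\xi|^{-2s}\d\xi$. These classical identities express that $|v|^3/(96\pi)$ and $-|v|/(8\pi)$ are fundamental solutions of $-\Delta^3$ and $\Delta^2$. The functional $\I$ is the energy distance of statistics \cite{SR13}. Under \eqref{eq:zero} we have $|\hat h(\xi)|\leq\|h\|_{L^1_2}\min(1,|\xi|^2)$, so that $\|h\|_{\dot H^{-3}}\leq C\|h\|_{L^1_2}$.

Recall that for $\alpha=1$ and $\mu=\kappa=0$, every probability density in $L^1_2$ generates a unique energy-conserving solution. It is continuous in $L^1_2$ up to $t=0$ and has moments of all orders for $t>0$ \cite{MW99}.

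\begin{theo}\label{theo:elastic}
Let $f,g$ be two such solutions of $\partial_tf=\Q_1(f,f)$, with the same momentum $u$ and the same thermal energy $\Theta=\int|v-u|^2f\d v$. Then $t\mapsto\|f(t)-g(t)\|_{\dot H^{-3}}$ is nonincreasing. More precisely, for a universal constant $c>0$,
\[
\|f(t)-g(t)\|_{\dot H^{-3}}\leq\frac{\|f_0-g_0\|_{\dot H^{-3}}}{1+c\,\Theta^{-1/4}\,t\,\|f_0-g_0\|_{\dot H^{-3}}},\qquad t\geq0 .
\]
\end{theo}

\subsection{Method of proof}

Since $\Gamma_\phi$ is symmetric, for $h=f-g$ and $\bar f=(f+g)/2$ we have
\begin{equation}\label{eq:diff}
\int\big(\Q_\alpha(f,f)-\Q_\alpha(g,g)\big)\phi\d v=\int\bar f(w)\Big(\int h(v)\Gamma_\phi(v,w)\d v\Big)\d w .
\end{equation}
We estimate the inner integral for each fixed $w$, so that no information on $\bar f$ is needed. As $\N$ is invariant under translations, we may take $w=0$. Now $\phi\mapsto\Gamma_\phi(\cdot,0)$ commutes with rotations and is homogeneous under dilations. Hence spherical harmonics and a Fourier transform in $\log|v|$ diagonalize the dissipation of $\N$. We show that all the resulting symbols have the good sign, for every $\alpha$. The only unfavourable term is a multiple of $(\int|v|^2h)^2$.

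In the inelastic case two solutions have different energies in general, so this term cannot be ignored. It vanishes, however, when $g$ is a rotation of $f$. We deduce that solutions become isotropic exponentially fast.

It remains to compare isotropic solutions. For them $H_{f-g}$ satisfies a linear equation with a loss term and an integral gain term. If the gain kernel were nonnegative, the balance of energy would give a contraction in $L^1(\mathrm dE)$, in the spirit of Crandall and Tartar \cite{CT80}. The kernel is nonnegative for $\alpha=1$ but not for $\alpha<1$. We prove that its negative part uses up at most two thirds of the contraction provided by the loss of energy.

\subsection{Structure of the paper}

Section \ref{sec:sob} contains the inequality for $\N$, and Section \ref{sec:iso} the inequality for isotropic distributions. In Section \ref{sec:appl} we apply them to prove Theorems \ref{theo:elastic}, \ref{theo:bath} and \ref{main}, in this order. The signs of the symbols are checked in Appendix \ref{app}.

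\section{Inequalities in a negative Sobolev norm}\label{sec:sob}

The result of this section is the following. The letters $c,C$ denote positive universal constants.

\begin{theo}\label{theo:N}
Let $\alpha\in[0,1]$, let $h\in L^1_4$ be nonzero and satisfy \eqref{eq:zero}, and set $\phi=|\cdot|^3*h$. Then, for every $w\in\R^3$,
\begin{equation}\label{eq:Nineq}
\int h(v)\Gamma_\phi(v,w)\d v\leq\frac{1+\alpha}{3(3-\alpha)}\Big(\int|v|^2h\d v\Big)^2-c\,\frac{\N(h)^{3/2}}{\I(h)^{1/2}} .
\end{equation}
\end{theo}

We need three lemmas; the theorem is proved after them. Let $(Y_{lj})$ be a real orthonormal basis of spherical harmonics, $l$ being the degree, and let $P_l$ be the Legendre polynomials. We write $v=r\omega$ with $\omega\in\mathbb S^2$, and in this section $t=\log r$. We call $h$ \emph{elementary} if it satisfies \eqref{eq:zero} and is a finite sum of terms $h_{lj}(r)Y_{lj}(\omega)$ with $h_{lj}\in C_c^\infty(0,\infty)$. For such $h$ the function $\phi=|\cdot|^3*h$ is smooth, and we define $A_{lj}$ by
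\begin{equation}\label{eq:A}
\phi(r\omega)-\phi(0)=r\sum_{l,j}A_{lj}(t)Y_{lj}(\omega).
\end{equation}

For $|u|<|v|$, the component of degree $l$ of $|v-u|^3$ is a combination of $|u|^k|v|^{3-k}$ with $k=l,l+2,l+4$ (see \cite{Sa64}). For $l=0$ it equals $|v|^3+2|v||u|^2+|u|^4/(5|v|)$. Therefore $A_{lj}$ is a finite sum of exponentials near $t=\pm\infty$. By \eqref{eq:zero} none of them grows, and $A_{lj}'$ is in the Schwartz class. The limits $A_{lj}(\pm\infty)$ vanish, except possibly for $A_{1j}(-\infty)$, $A_{2j}(+\infty)$ and
\begin{equation}\label{eq:A0}
A_{00}(+\infty)=2\sqrt{4\pi}\int|v|^2h\d v .
\end{equation}
For $z\in i\R$ and $\tau\in\R$ we introduce the symbols
\begin{gather}
p_l(z)=(l-1-z)(l+1-z)(l+3-z)(l+2+z)(l+z)(l-2+z),\label{eq:p}\\
\sigma_l(z)=\frac2{1-\delta^2}\int_\delta^1s^{2+z}P_l\Big(\frac{s^2+\delta}{(1+\delta)s}\Big)\d s+\frac2{\beta^2}\int_0^\beta s^{2+z}P_l\Big(\frac s\beta\Big)\d s-1,\label{eq:sigma}\\
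S_l(\tau)=-\Re\big(p_l(-i\tau)\sigma_l(i\tau)\big).\notag
\end{gather}

\begin{lemme}\label{lem:diag}
If $h$ is elementary, then
\[
\int h(v)\Gamma_\phi(v,0)\d v=\frac{\beta}{3(1+\delta)}\Big(\int|v|^2h\Big)^2+\frac{5\sigma_2(0)}{8\pi}\sum_jA_{2j}(+\infty)^2-\frac1{192\pi^2}\sum_{l,j}\int_\R S_l(\tau)\big|\widehat{A_{lj}'}(\tau)\big|^2\frac{\mathrm d\tau}{\tau^2}.
\]
\end{lemme}

\begin{proof}
Take $v=r\omega$ and $v_*=0$ in \eqref{eq:coll}. Under the probability measure $\frac1{2\pi}|\omega\cdot n|\d n$, the variable $\chi=|\omega\cdot n|$ has density $2\chi$ on $(0,1)$, and the azimuth around $\omega$ is uniform. Moreover
\[
|v'|^2=r^2\big(1-(1-\delta^2)\chi^2\big),\quad v'\cdot\omega=r(1-\beta\chi^2),\quad|v_*'|=r\beta\chi,\quad v_*'\cdot\omega=r\beta\chi^2 .
\]
Thus $s=|v'|/r$ has density $2s/(1-\delta^2)$ on $(\delta,1)$, and the angle between $v'$ and $\omega$ has cosine $(s^2+\delta)/((1+\delta)s)$. Likewise $s=|v_*'|/r$ has density $2s/\beta^2$ on $(0,\beta)$, and the corresponding cosine is $s/\beta$. The mean of $Y_{lj}$ over a circle at angle $\vartheta$ from $\omega$ is $P_l(\cos\vartheta)Y_{lj}(\omega)$. Hence
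\[
\Gamma_\phi(r\omega,0)=r^2\sum_{l,j}\big(\sigma_l(\partial_t)A_{lj}\big)(t)\,Y_{lj}(\omega),
\]
where $\sigma_l(\partial_t)A$ is obtained from \eqref{eq:sigma} by replacing $s^z$ with $A(t+\log s)$ and the last term with $-A(t)$. On the other hand, $-\Delta(r^kY_{lj})=(l-k)(l+k+1)r^{k-2}Y_{lj}$ gives
\[
96\pi h=-\Delta^3\phi=r^{-5}\sum_{l,j}\big(p_l(\partial_t)A_{lj}\big)(t)\,Y_{lj}(\omega).
\]
As $\mathrm dv=r^3\d t\d\omega$, we obtain
\begin{equation}\label{eq:sum}
96\pi\int h\,\Gamma_\phi(\cdot,0)\d v=\sum_{l,j}\int_\R p_l(\partial_t)A_{lj}\;\sigma_l(\partial_t)A_{lj}\d t .
\end{equation}

For $l\geq3$ the function $A_{lj}$ is in the Schwartz class, and we use Plancherel's identity. For $l\leq2$ we have $p_l(0)=0$. Dropping the indices, write
\[
p(z)=z\tilde p(z),\qquad\tilde p(z)=p'(0)+z\check p(z),\qquad\sigma(z)=\sigma(0)+z\tilde\sigma(z).
\]
Then $\sigma(\partial_t)A=\sigma(0)A+\tilde\sigma(\partial_t)A'$, where $\tilde\sigma(\partial_t)$ is the convolution with an integrable function. After one integration by parts, the corresponding term of \eqref{eq:sum} becomes
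\[
\frac{p'(0)\sigma(0)}2\big[A^2\big]_{-\infty}^{+\infty}+\int_\R\Big(\tilde p(\partial_t)A'\;\tilde\sigma(\partial_t)A'-\sigma(0)\,A'\,\check p(\partial_t)A'\Big)\d t .
\]
For $z=i\tau$,
\[
\frac{p(-z)\sigma(z)}{\tau^2}=\tilde p(-z)\tilde\sigma(z)-\sigma(0)\check p(-z)+\frac{p'(0)\sigma(0)}{z},
\]
and the last term is purely imaginary. So the integral above equals $-\frac1{2\pi}\int S_l|\widehat{A'}|^2\tau^{-2}\d\tau$.

It remains to evaluate the boundary terms. We have $p_0'(0)=12$ and
\[
\sigma_0(0)=\frac23\Big(1+\frac{\delta^2}{1+\delta}\Big)+\frac23\beta-1=\frac\beta{3(1+\delta)} .
\]
Conservation of momentum gives $\sigma_1(0)=0$, and $p_2'(0)=120$. We conclude by \eqref{eq:A0}.
\end{proof}

The next lemma is proved in Appendix \ref{app}. Set
\[
W_l(\tau)=(1+l^2+\tau^2)^2\big(\tau^2+l^2\one_{l\geq3}\big).
\]

\begin{lemme}\label{lem:symbol}
For all $\alpha\in[0,1]$, $l\geq0$ and $\tau\in\R$, one has $\sigma_2(0)<0$ and $S_l(\tau)\geq c\,W_l(\tau)$.
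\end{lemme}

\begin{lemme}\label{lem:coer}
If $h\neq0$ is elementary, then
\[
\E(h):=\sum_{l,j}\int_\R W_l(\tau)\big|\widehat{A_{lj}'}(\tau)\big|^2\frac{\mathrm d\tau}{\tau^2}\geq c\,\frac{\N(h)^{3/2}}{\I(h)^{1/2}} .
\]
\end{lemme}

\begin{proof}
Let $U=\Delta\phi=12|\cdot|*h$. By \eqref{eq:zero}, $U=O(1/r)$ at infinity. By \eqref{eq:NI}, $\|\nabla U\|_{L^2}^2$ and $\|\Delta U\|_{L^2}^2$ are fixed multiples of $\N(h)$ and $\I(h)$. Write $rU=\sum V_{lj}(r)Y_{lj}(\omega)$ and
\[
e(r)=\sum_{l,j}\Big(|\partial_rV_{lj}|^2+\one_{l\geq3}\,l(l+1)\frac{V_{lj}^2}{r^2}\Big).
\]
Since $V_{lj}=\big((1+\partial_t)(2+\partial_t)-l(l+1)\big)A_{lj}$, Plancherel's identity gives $\int_0^\infty re(r)\d r\leq C\E(h)$. Using Hardy's inequality $\int V^2r^{-2}\d r\leq4\int|\partial_rV|^2\d r$ for $l\leq2$, we also have
\[
\|\nabla U\|_{L^2}^2=\sum_{l,j}\int_0^\infty\Big(|\partial_rV_{lj}|^2+l(l+1)\frac{V_{lj}^2}{r^2}\Big)\d r\leq25\int_0^\infty e(r)\d r .
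\]
For any $R>0$, the part $r>R$ of the last integral is at most $C\E(h)/R$. For the other part, the inequalities of Agmon and Sobolev give
\begin{align*}
\int_0^Re(r)\d r&\leq2\int_{|v|<R}\Big(\frac{U^2}{|v|^2}+|\nabla U|^2\Big)\d v\leq CR\|U\|_{L^\infty}^2+CR^2\|\nabla U\|_{L^6}^2\\
&\leq CR\|\nabla U\|_{L^2}\|\Delta U\|_{L^2}+CR^2\|\Delta U\|_{L^2}^2 .
\end{align*}
Choose $R=\varepsilon\|\nabla U\|_{L^2}/\|\Delta U\|_{L^2}$ with $\varepsilon$ a small universal constant. Then this part is absorbed, and $\|\nabla U\|_{L^2}^2\leq C\E(h)/R$. This is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:N}]
Under \eqref{eq:zero}, the quantities $\int|v|^2h$, $\N(h)$ and $\I(h)$ are invariant under translations of $h$. So we may assume $w=0$. Since $|\phi(v)|\leq\|h\|_{L^1_3}(1+|v|)^3$, both sides of \eqref{eq:Nineq} are continuous on the set of nonzero $h\in L^1_4$ satisfying \eqref{eq:zero}. Elementary functions are dense in this set: approximate $h$ by a finite sum of the required form, then correct its mass and momentum with small multiples of fixed such sums. For elementary $h$ the result follows from Lemmas \ref{lem:diag}, \ref{lem:symbol} and \ref{lem:coer}, because $\beta/(1+\delta)=(1+\alpha)/(3-\alpha)$.
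\end{proof}

\begin{exa}
The energy term in \eqref{eq:Nineq} cannot be removed. Let $\alpha=1$, and let $h$ approach the uniform probability on the unit sphere minus the Dirac mass at $0$. In the limit $\phi=1+2r^2-r^3+r^4/5$ for $r\leq1$. Since $\Gamma_{|\cdot|^k}(v,0)=\frac{2-k}{2+k}|v|^{k+1}$ for $k>0$, the left side of \eqref{eq:Nineq} at $w=0$ tends to $\frac15-\frac1{15}>0$.
\end{exa}

\section{Inequalities for isotropic distributions}\label{sec:iso}

We prove that collisions dissipate the norm \eqref{eq:star}.

\begin{theo}\label{theo:W}
Let $\alpha\in[0,1]$ and $\kappa\geq0$. Let $f,g\in L^1_4$ be radial probability densities, and set $h=f-g$ and $\mathcal R=\Q_\alpha(f,f)-\Q_\alpha(g,g)+\kappa\LL h$. Then
\[
\limsup_{\varepsilon\to0^+}\frac{\|h+\varepsilon\mathcal R\|_*-\|h\|_*}{\varepsilon}\leq-\Big(\frac{1-\alpha^2}{12}\int|v|(f+g)\d v+\frac\kappa3\int|v|M\d v\Big)\|h\|_* .
\]
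\end{theo}

We argue by duality. Let $\mathcal C$ be the set of $\varphi\in C^1([0,\infty))$ with $|\varphi'|\leq1$. For radial $h$ with zero mass,
\begin{equation}\label{eq:dual}
\int\varphi(|v|^2)h\d v=\int_0^\infty\varphi'H_h\d E,\qquad\|h\|_*=\sup_{\varphi\in\mathcal C}\int\varphi(|v|^2)h\d v\leq\|h\|_{L^1_2} .
\end{equation}

Let $v$ and $v_*$ be uniformly distributed on the spheres of radii $r>0$ and $b>0$. Then $x=v\cdot n$ and $y=v_*\cdot n$ are independent and uniform on $[-r,r]$ and $[-b,b]$. Hence the mean of $\Gamma_{\varphi(|\cdot|^2)}(v,v_*)$ is $K_\varphi(r,b)+K_\varphi(b,r)$, where
\begin{equation}\label{eq:K}
K_\varphi(r,b)=\frac1{2rb}\int_{-r}^r\int_{-b}^b|x-y|\Big(\varphi\big(r^2-x^2+(\delta x+\beta y)^2\big)-\varphi(r^2)\Big)\d y\d x .
\end{equation}
The mean of $|q|$ is
\[
\nu(r,b)=\frac1{2rb}\int_{-r}^r\int_{-b}^b|x-y|\d y\d x=\max(r,b)+\frac{\min(r,b)^2}{3\max(r,b)} .
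\]
We define
\[
T_1\varphi=\frac1{2r}\partial_r\big[K_\varphi(r,b)\big]+\nu(r,b)\varphi'(r^2),\qquad T_2\varphi=\frac1{2r}\partial_r\big[K_\varphi(b,r)\big].
\]
These two terms come from the particle itself and from its partner, respectively. We denote by $\mathrm{id}$ the function $\varphi(E)=E$.

\subsection{The contribution of the first particle}

\begin{lemme}\label{lem:own}
For $\varphi\in\mathcal C$ one has $|T_1\varphi|\leq T_1\mathrm{id}$.
\end{lemme}

\begin{proof}
It suffices to show that $\varphi'\geq0$ implies $T_1\varphi\geq0$, and to apply this to $\mathrm{id}\pm\varphi$. For $a>0$ let $K_a$ be given by \eqref{eq:K} with $\varphi=\one_{(a^2,\infty)}$. As a function of $r$, it has a jump $-\nu(a,b)$ at $r=a$. We shall prove that it is nondecreasing on $(0,a)$ and on $(a,\infty)$. Then $K_a(r,b)+\nu(a,b)\one_{r>a}$ is nondecreasing in $r$, and integration against $\varphi'(a^2)\d(a^2)$ gives the claim.

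We replace $y$ with $x'=\delta x+\beta y$ and put $m=\beta b$. Then $|x-y|\d y=\beta^{-2}|x-x'|\d x'$, and the range of $x'$ is $|x'-\delta x|<m$. The integrand in \eqref{eq:K} is even in $(x,x')$.

\smallskip\noindent\emph{The case $r>a$.} Taking $p=r^2-x^2$ as a variable for $x>0$, we find
\[
-2\beta^2b\,K_a(r,b)=\frac1r\int_0^{a^2}I\big(\sqrt{r^2-p},\sqrt{a^2-p}\big)\d p,\qquad I(x,\gamma)=\int_{[-\gamma,\gamma]\cap[\delta x-m,\delta x+m]}\Big(1-\frac{x'}x\Big)\d x' .
\]
It is enough to check that the continuous function $I(x,\gamma)\geq0$ is nonincreasing in $x>\gamma$. If the two intervals are disjoint or nested, $I$ equals $0$, $2\gamma$ or $2\beta m$. Otherwise their intersection is $[\delta x-m,\gamma]$ with $\gamma<\delta x+m$, and
\[
2I=\frac{(\beta x+m)^2-(x-\gamma)^2}{x},\qquad2\,\partial_xI=\frac{\gamma^2-m^2}{x^2}-(1-\beta^2).
\]
If $m\geq\beta x$, this derivative is nonpositive because $\gamma<x$. If $m<\beta x$, it is nonpositive because $\gamma^2-m^2\leq\delta^2x^2+2\delta xm\leq(1-\beta^2)x^2$.

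\smallskip\noindent\emph{The case $r<a$.} Put $\gamma(x)=\sqrt{a^2-r^2+x^2}>|x|$ and $k(x)=\delta x+m$. Integrating over $\gamma(x)<x'<k(x)$, we get
\[
2\beta^2b\,K_a(r,b)=\frac1r\int_{-r}^r\psi\d x,\qquad\psi=\big((k-x)^2-(\gamma-x)^2\big)\one_{k>\gamma}.
\]
Since $\gamma$ is convex, the set $J=\{|x|\leq r:\ k>\gamma\}$ is an interval. We may assume that it is not empty, and call $x_1<x_2$ its endpoints and $\ell\leq2r$ its length. On $J$ we have $\psi=B-2xe$, where $B=k^2-\gamma^2$ and $e=(k-\gamma)_+$, and also $\partial_r\psi=2r(1-x/\gamma)$. Thus
\[
D:=r^2\partial_r\Big(\frac1r\int_{-r}^r\psi\d x\Big)=r\big(\psi(r)+\psi(-r)\big)-\int_J\psi\d x+2r^2\int_J\Big(1-\frac x\gamma\Big)\d x .
\]
The last integral equals $\beta\ell+e(x_2)-e(x_1)$. Either $x_2=r$, or $\psi(r)=B(x_2)=e(x_2)=0$. In both cases $\psi(r)=B(x_2)-2re(x_2)$. Similarly $\psi(-r)=B(x_1)+2re(x_1)$. The function $B$ is a quadratic polynomial with leading coefficient $-(1-\delta^2)$, so
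\[
\int_JB\d x=\frac\ell2\big(B(x_1)+B(x_2)\big)+\frac{1-\delta^2}6\ell^3 .
\]
Altogether,
\[
D=\Big(r-\frac\ell2\Big)\big(B(x_1)+B(x_2)\big)+2\int_{-r}^rxe(x)\d x+\beta\ell\Big(2r^2-\frac{1+\delta}6\ell^2\Big).
\]
The first and third terms are nonnegative. So is the second, since $e(x)\geq e(-x)$ for $x\geq0$.
\end{proof}

\subsection{The contribution of the second particle}

The operator $T_2$ is not positive when $\alpha<1$. We bound its negative part.

\begin{lemme}\label{lem:partner}
For $\varphi\in\mathcal C$ one has $|T_1\varphi|+|T_2\varphi|\leq\nu(r,b)-\frac23\beta\delta\,b$.
\end{lemme}

\begin{proof}
From \eqref{eq:K}, $K_\varphi(b,r)=\frac1r\int_0^rG_\varphi(x)\d x$, where
\[
G_\varphi(x)=\frac1b\int_{x-b}^{x+b}|u|\big(\varphi(E(u))-\varphi(b^2)\big)\d u,\qquad E(u)=b^2+2\beta xu-(1-\delta^2)u^2 .
\]
Hence
\begin{equation}\label{eq:T2}
T_2\varphi=\frac1{2r^3}\int_0^rx\,G_\varphi'(x)\d x .
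\end{equation}
When differentiating $G_\varphi$, we write the boundary terms as
\[
\varphi(E(x\pm b))-\varphi(b^2)=2\beta\int_0^{x\pm b}\varphi'(E(u))\big(x-(1+\delta)u\big)\d u .
\]
This gives $G_\varphi'(x)=\frac{2\beta}b\int_\R\varphi'(E(u))\,w(u)\d u$, with
\[
w(u)=\begin{cases}u^2+(x+b)\big(x-(1+\delta)u\big),&(x-b)_+<u<x+b,\\[2pt]
2b\big(x-(1+\delta)u\big),&0<u<x-b,\\[2pt]
-u^2+(b-x)\big(x-(1+\delta)u\big),&x-b<u<0,\end{cases}
\]
and $w=0$ elsewhere. The parabola $E$ is symmetric about $u_0=x/(1+\delta)$. So only the function $\tilde w(\xi)=w(u_0+\xi)+w(u_0-\xi)$, $\xi>0$, matters. Denoting its negative part by $\tilde w_-$, we have
\begin{equation}\label{eq:Gbound}
|G_\varphi'(x)|\leq G_{\mathrm{id}}'(x)+\frac{4\beta}b\int_0^\infty\tilde w_-\d\xi .
\end{equation}
We claim that
\begin{equation}\label{eq:neg}
\int_0^\infty\tilde w_-\d\xi\leq\frac\delta3\Lambda(x),\qquad\Lambda(x):=(x+b)^3-|x-b|^3 .
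\end{equation}
Note that $x+b=u_0+(b+\delta u_0)$ and $x-b=u_0-(b-\delta u_0)$. There are three ranges of $\xi$ in which $\tilde w$ can be nonzero.

\smallskip
(i) $0<\xi<u_0$. Here $\tilde w\geq0$. Indeed $w(u_0-\xi)>0$, so we may assume $u_0+\xi<x+b$. On $(0,x+b)$ the function $w$ is the sum of a constant multiple of $u-u_0$, which cancels in $\tilde w$, and of a nonnegative function. The latter is $u^2$ if $x\leq b$. If $x>b$, it is
\[
\big(u(u-x+b)+(x-b)(x-\delta u)\big)\one_{u>x-b},
\]
which is nonnegative because $\delta u\leq(x+b)/2\leq x$.

\smallskip
(ii) $u_0<\xi<b-\delta u_0$. This range is empty unless $x<b$. Here
\[
\tilde w=2u_0\xi\big(2-(1+\delta)^2\big)\geq-\delta x\xi,
\]
since $(1+\delta)^2-2\leq\delta/2$. The contribution to \eqref{eq:neg} is at most $\delta xb^2/2$.

\smallskip
(iii) $\max(u_0,b-\delta u_0)<\xi<b+\delta u_0$. Here $w(u_0-\xi)=0$. With $\eta=b+\delta u_0-\xi$, which satisfies $0<\eta\leq2\delta u_0\leq x$, we get
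\[
\tilde w=(x+b)(\beta x-\delta b-\beta\eta)+\eta^2\geq-\delta b(x+b).
\]
The contribution to \eqref{eq:neg} is at most $\delta xb(x+b)$.

\smallskip
If $x\leq b$, the total is at most $\delta x(2b^2+x^2/2)$, while $\Lambda=2x(3b^2+x^2)$. If $x>b$, the total is at most $2\delta x^2b$, while $\Lambda=2b(3x^2+b^2)$. This proves \eqref{eq:neg}.

Finally, a collision changes the total energy by $-2\beta\delta(x-y)^2$. Hence
\[
K_{\mathrm{id}}(r,b)+K_{\mathrm{id}}(b,r)=-\frac{2\beta\delta}{rb}\int_0^r\int_{-b}^b|x-y|^3\d y\d x,\qquad T_1\mathrm{id}+T_2\mathrm{id}=\nu-\frac{\beta\delta}{r^3b}\int_0^rx\Lambda(x)\d x .
\]
Combining this with Lemma \ref{lem:own} and \eqref{eq:T2}--\eqref{eq:neg}, we obtain
\[
|T_1\varphi|+|T_2\varphi|\leq\nu-\frac{\beta\delta}{3r^3b}\int_0^rx\Lambda(x)\d x .
\]
The lemma follows because $\Lambda(x)\geq6xb^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:W}]
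Denote by $K^0_\varphi$ and $T_1^0$ the above objects for $\alpha=1$; they describe the operator $\LL$. After an elastic collision the mean of $|v'|^2$ is $(|v|^2+|v_*|^2)/2$, so $K^0_{\mathrm{id}}(r,b)=\frac12\nu(r,b)(b^2-r^2)$. The formula for $\nu$ shows that $\frac1{2r}\partial_r\big(\nu(r,b)(r^2-b^2)\big)\geq\frac23b$. By Lemma \ref{lem:own},
\begin{equation}\label{eq:T10}
|T_1^0\varphi|\leq\nu(r,b)-\frac b3,\qquad\varphi\in\mathcal C .
\end{equation}
Let $\lambda_0$ be the quantity in brackets in the statement, and let
\[
\bar\nu(E)=\int\nu(\sqrt E,|w|)\,(\bar f+\kappa M)(w)\d w\leq C(1+\sqrt E),
\]
where $C$ depends on $f,g,\kappa,\theta$. By \eqref{eq:diff} and \eqref{eq:dual},
\[
\int\varphi(|v|^2)\mathcal R\d v=\int_0^\infty H_h\big(-\bar\nu\varphi'+\bar T\varphi\big)\d E .
\]
Here $\bar T\varphi$ is the integral of $T_1\varphi+T_2\varphi$ against $\bar f(w)$ plus that of $T_1^0\varphi$ against $\kappa M(w)$, with $b=|w|$. As $\beta\delta=(1-\alpha^2)/4$, Lemma \ref{lem:partner} and \eqref{eq:T10} give $|\bar T\varphi|\leq\bar\nu-\lambda_0$. Taking the supremum over $\varphi\in\mathcal C$, we find
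\[
\|h+\varepsilon\mathcal R\|_*\leq\int_0^\infty|H_h|\big(|1-\varepsilon\bar\nu|+\varepsilon\bar\nu-\varepsilon\lambda_0\big)\d E\leq(1-\varepsilon\lambda_0)\|h\|_*+\varepsilon^2\int_0^\infty|H_h|\bar\nu^2\d E .
\]
The last integral is finite because $h\in L^1_4$.
\end{proof}

\section{Some applications}\label{sec:appl}

\subsection{Contraction for the elastic Boltzmann equation}

Let $f,g$ be solutions of \eqref{eq:B} with $\kappa=0$ which have the same momentum and, at all times, the same energy. Put $h=f-g$. We test \eqref{eq:Duh} against $|\cdot|^3*(h(t)+h(s))$, divide by $t-s$ and let $t-s\to0$. With $\phi=|\cdot|^3*h$, this gives
\[
\ddt\N(h)=2\int\big(\Q_\alpha(f,f)-\Q_\alpha(g,g)\big)\phi\d v+2\mu\int h\,\Delta\phi\d v .
\]
By \eqref{eq:diff}, Theorem \ref{theo:N} and $\Delta|v|^3=12|v|$,
\begin{equation}\label{eq:dN}
\ddt\N(h)\leq-2c\,\frac{\N(h)^{3/2}}{\I(h)^{1/2}}-24\mu\,\I(h),\qquad t>0,
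\end{equation}
the right side being read as $0$ when $h=0$.

\begin{proof}[Proof of Theorem \ref{theo:elastic}]
We have $\I(h)\leq2\iint|v-w|f(v)g(w)\leq2\sqrt{2\Theta}$. Thus \eqref{eq:dN} shows that $\N(h)$ is nonincreasing, and that $\ddt\N(h)^{-1/2}\geq c\,\Theta^{-1/4}$ as long as $h\neq0$. We integrate this inequality. It extends to $t=0$ because $\|h\|_{\dot H^{-3}}$ is continuous for the $L^1_2$ norm.
\end{proof}

\subsection{Trend to equilibrium with a particle bath}

We first note that the heat flow does not increase our norm:
\begin{equation}\label{eq:heat}
\|e^{s\Delta}h\|_*\leq\|h\|_*,\qquad s\geq0 .
\end{equation}
Indeed, let $\phi=\varphi(|\cdot|^2)$ with $\varphi\in\mathcal C$. Then $\partial_1\phi$ is odd in $v_1$ and $|\partial_1\phi|\leq2|v_1|$. The maximum principle in the half-space $v_1>0$ gives $|\partial_1e^{s\Delta}\phi|\leq2|v_1|$. So $e^{s\Delta}\phi$ is again of the form $\tilde\varphi(|\cdot|^2)$ with $\tilde\varphi\in\mathcal C$, and \eqref{eq:heat} follows from \eqref{eq:dual}.

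\begin{proof}[Proof of Theorem \ref{theo:bath}]
With the notation of Theorem \ref{theo:W}, \eqref{eq:Duh} and \eqref{eq:Qcont} give
\begin{equation}\label{eq:step}
h(t+\varepsilon)=e^{\varepsilon\mu\Delta}\big(h(t)+\varepsilon\mathcal R(t)\big)+o(\varepsilon)\qquad\text{in }L^1_2 .
\end{equation}
All terms are radial and have zero mass. By \eqref{eq:dual}, \eqref{eq:heat} and Theorem \ref{theo:W}, the upper right derivative of the continuous function $\|h(t)\|_*$ is at most $-\frac\kappa3\big(\int|v|M\big)\|h(t)\|_*$. Since $\int|v|M\d v=\sqrt{8\theta/\pi}$, the result follows.
\end{proof}

\subsection{Trend to equilibrium with a heat bath}

From now on $0<\alpha<1$, $\mu>0$ and $\kappa=0$, and constants may depend on $\alpha$ and $\mu$. We recall the usual a priori bounds (compare \cite{GPV04}), with a proof which shows that they do not depend on the solution.

\begin{lemme}\label{lem:apriori}
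Every solution with zero momentum satisfies $\|f(t)\|_{L^1_4}+\|\nabla f(t)\|_{L^1}\leq C$ for $t\geq1$.
\end{lemme}

\begin{proof}
Let $m_k=\int|v|^kf\d v$. By Jensen's inequality $\ddt m_2\leq-\frac{\beta\delta}2m_2^{3/2}+6\mu$, so $m_2\leq C$ for $t\geq1/4$. The function $\Gamma_{|\cdot|^4}$ is symmetric, locally Lipschitz and homogeneous of degree $5$. Moreover
\[
\Gamma_{|\cdot|^4}(v,0)=\tfrac13(\delta^2+\delta^4+\beta^4-2)|v|^5\leq-\tfrac13|v|^5 .
\]
Hence $\Gamma_{|\cdot|^4}\leq-\frac13(|v|^5+|v_*|^5)+C(|v|^4|v_*|+|v||v_*|^4)$, and
\[
\ddt m_4\leq-\tfrac13m_4^{5/4}+Cm_1m_4+20\mu m_2 .
\]
Thus $m_4\leq C$ and $\|\Q_\alpha(f,f)\|_{L^1}\leq C$ for $t\geq1/2$. The bound on the gradient follows from \eqref{eq:Duh} on $[t-1/2,t]$ and from $\|\nabla e^{s\Delta}u\|_{L^1}\leq Cs^{-1/2}\|u\|_{L^1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be a solution with zero momentum. We denote by $\Pi$ the average over rotations.

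\smallskip\noindent\emph{Step 1: the solution becomes isotropic.} For $O\in SO(3)$, the function $f_O(t,v)=f(t,Ov)$ is a solution with the same momentum and energy as $f$. We apply \eqref{eq:dN}, together with $a+b\geq a^{2/3}b^{1/3}$, and get
\[
\ddt\N(f-f_O)\leq-c\,\mu^{1/3}\N(f-f_O).
\]
Using Lemma \ref{lem:apriori} at $t=1$ and averaging over $O$, we obtain
\begin{equation}\label{eq:iso}
\|f(t)-\Pi f(t)\|_{\dot H^{-3}}\leq Ce^{-c\mu^{1/3}t},\qquad t\geq1 .
\end{equation}
In particular, every steady state with zero momentum is radial.

We turn \eqref{eq:iso} into a strong estimate. Let $u=f(t)-\Pi f(t)$ and $0<s\leq1$. By Lemma \ref{lem:apriori}, $\|u-e^{s\Delta}u\|_{L^1}\leq C\sqrt s$ and $\|e^{s\Delta}u\|_{L^1_2}\leq C$. Splitting $\R^3$ into a ball and its complement, we find
\[
\|e^{s\Delta}u\|_{L^1}\leq C\|e^{s\Delta}u\|_{L^2}^{4/7}\leq C\big(s^{-3/2}\|u\|_{\dot H^{-3}}\big)^{4/7}.
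\]
We choose $s=e^{-\varepsilon t}$ with $\varepsilon$ small, and interpolate with the bound in $L^1_4$. This yields, for some $\lambda_1>0$,
\begin{equation}\label{eq:iso2}
\|f(t)-\Pi f(t)\|_{L^1_3}\leq Ce^{-\lambda_1t},\qquad t\geq1 .
\end{equation}

\smallskip\noindent\emph{Step 2: the isotropic part converges.} Let $F$ be a steady state with zero momentum, as provided by \cite{GPV04}. It is radial by Step 1. The function $h=\Pi f-F$ satisfies \eqref{eq:step} with
\[
\mathcal R=\Q_\alpha(\Pi f,\Pi f)-\Q_\alpha(F,F)+Z,\qquad Z=\Pi\big(\Q_\alpha(f,f)-\Q_\alpha(\Pi f,\Pi f)\big).
\]
By \eqref{eq:Qcont}, \eqref{eq:dual} and \eqref{eq:iso2}, $\|Z(t)\|_*\leq Ce^{-\lambda_1t}$ for $t\geq1$. Theorem \ref{theo:W} and \eqref{eq:heat} then bound the upper right derivative of $\|h(t)\|_*$ by
\[
-\frac{1-\alpha^2}{12}\Big(\int|v|F\d v\Big)\|h(t)\|_*+Ce^{-\lambda_1t}.
\]
As $\|h(1)\|_*\leq C$, we get $\|h(t)\|_*\leq Ce^{-\lambda_2t}$ for $t\geq1$ and some $\lambda_2>0$.

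If $\chi$ is radial and $|\chi|\leq1$, the gradient of $e^{s\Delta}\chi$ vanishes at $0$ and its Hessian is bounded by $C/s$. Hence $\|e^{s\Delta}h\|_{L^1}\leq Cs^{-1}\|h\|_*$ by \eqref{eq:dual}. It follows that
\[
\|h\|_{L^1}\leq C\sqrt s+Cs^{-1}\|h\|_*,
\]
and the choice $s=e^{-\lambda_2t/2}$ shows that $\|h(t)\|_{L^1}$ decays exponentially. Together with \eqref{eq:iso2}, this gives $\|f(t)-F\|_{L^1}\leq Ce^{-\lambda t}$ for $t\geq1$. For $t\leq1$ the estimate is trivial. Taking for $f$ any other steady state with zero momentum, we see that $F$ is unique. So the constants depend only on $\alpha$ and $\mu$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:symbol}}\label{app}

The functions $S_l$ are even, so we take $z=i\tau$ with $\tau>0$. Put $L_\delta=\log(1/\delta)$ and $L_\beta=\log(1/\beta)$. If $\delta=0$, terms containing a positive power of $\delta$ are zero. We shall use $\Re(-zX)=\tau\Im X$ and the elementary bounds
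\begin{gather}
\big|\Im\big((a+ib\tau)e^{-i\tau L}\big)\big|\leq\tau\big(|a|L+|b|\big)\qquad(a,b\in\R,\ L\geq0),\label{eq:e1}\\
\beta(L_\beta+x)\leq e^{x-1}\quad(x\geq0),\qquad\quad\zeta:=\frac{2\delta^3L_\delta}{1-\delta^2}\leq\frac{\log2}3<0.232 .\label{eq:e2}
\end{gather}
The first bound in \eqref{eq:e2} follows by maximizing $e^{-L}(L+x)$ in $L$. The second holds because $\zeta$ increases with $\delta\in[0,1/2]$. In particular $\zeta+2\beta L_\beta<0.97$.

\medskip\noindent\textbf{\textit{The case $l=0$.}} Here $p_0(-z)=-z(1+\tau^2)(4+\tau^2)(3+z)$, and
\[
X_0:=(3+z)\sigma_0(z)=\frac{2(1-\delta^{3+z})}{1-\delta^2}+2\beta^{1+z}-3-z .
\]
By \eqref{eq:e1}, $\Im X_0/\tau\leq\zeta+2\beta L_\beta-1<-0.03$. Hence $S_0\geq0.03\,\tau^2(1+\tau^2)(4+\tau^2)$.

\medskip\noindent\textbf{\textit{The case $l=1$.}} Here $p_1(-z)=-z(1+\tau^2)(2+z)(4+z)(3-z)$. With $N=2/((1-\delta)(1+\delta)^2)$,
\[
\sigma_1(z)=N\frac{1-\delta^{4+z}}{4+z}+N\delta\frac{1-\delta^{2+z}}{2+z}+\frac{2\beta^{1+z}}{4+z}-1 .
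\]
So $X_1:=(2+z)(4+z)(3-z)\sigma_1(z)$ equals
\[
(6+\tau^2+i\tau)\big(N-N\delta^{4+z}+2\beta^{1+z}-4-i\tau\big)+(12+\tau^2-i\tau)\big(N\delta-N\delta^{3+z}\big).
\]
By \eqref{eq:e1},
\[
\frac{\Im X_1}\tau\leq\frac2{(1+\delta)^2}+\frac{2\delta^3}{1-\delta^2}+12\zeta+12\beta L_\beta+2\beta-10+(\zeta+2\beta L_\beta-1)\tau^2 .
\]
We have $2/(1+\delta)^2\leq2\beta$, $2\delta^3/(1-\delta^2)\leq1/3$ and $12\beta L_\beta+4\beta\leq12e^{-2/3}<6.17$. The constant term is therefore less than $-0.7$, and $S_1\geq\tau^2(1+\tau^2)(0.7+0.03\tau^2)$.

\medskip\noindent\textbf{\textit{The case $l=2$.}} Here $p_2(-z)=-z(1+z)(3+z)(5+z)R$, with $R=(4-z)(2-z)$. Computing the integrals in \eqref{eq:sigma}, we find
\[
X_2:=(1+z)(3+z)(5+z)R\,\sigma_2(z)=\frac{RA}D-\frac{\delta^{3+z}RB}D+2\beta^{1+z}(1+z)(2+z)R-(1+z)(3+z)(5+z)R,
\]
where $D=(1-\delta)(1+\delta)^3$ and
\begin{align*}
A&=4+20\delta+40\delta^2+(6+24\delta+18\delta^2)z+2(1+\delta)^2z^2,\\
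B&=40+20\delta+4\delta^2+(18+24\delta+6\delta^2)z+2(1+\delta)^2z^2 .
\end{align*}
We estimate the four terms in turn. For the first,
\[
\frac{\Im(RA)}{D\tau}=\frac{24(1+4\delta)}{(1+\delta)^3}+\frac{6\tau^2}{(1+\delta)^2}\leq\frac{24(1+4\delta)}{1+3\delta}+6\tau^2\leq28.8+6\tau^2 .
\]
For the second,
\begin{align*}
\Re(RB)&=8(40+20\delta+4\delta^2)+(52+92\delta+16\delta^2)\tau^2+2(1+\delta)^2\tau^4,\\
\Im(RB)/\tau&=-24(1-\delta)(4+\delta)-6(1-\delta^2)\tau^2 .
\end{align*}
The functions $\delta^3L_\delta/D$ and $\delta^3|\Im(RB)|/D$ increase with $\delta\in[0,1/2]$. So the bound given by \eqref{eq:e1} is largest at $\delta=1/2$, and
\[
\frac{|\Im(\delta^{3+z}RB)|}{D\tau}\leq\frac{2\log2}{27}\Big(408+102\tau^2+\frac92\tau^4\Big)+4+\frac{\tau^2}3\leq25+5.6\tau^2+0.232\tau^4 .
\]
For the third, $(1+z)(2+z)R=(4+\tau^2)(4+\tau^2+3i\tau)$. Its contribution to $\Im X_2/\tau$ is at most
\[
32\beta\big(L_\beta+\tfrac34\big)+16\beta\big(L_\beta+\tfrac38\big)\tau^2+2\beta L_\beta\tau^4\leq25+8.6\tau^2+0.736\tau^4,
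\]
by \eqref{eq:e1} and \eqref{eq:e2}. The fourth term contributes exactly $-(94+23\tau^2+\tau^4)$. Adding up,
\[
S_2=-\tau\Im X_2\geq\tau^2(15+2\tau^2+0.03\tau^4).
\]
Finally, bounding $P_2$ by $1$ in the first integral of \eqref{eq:sigma},
\[
\sigma_2(0)+1\leq\frac23\Big(1+\frac{\delta^2}{1+\delta}\Big)+\frac4{15}\beta .
\]
The right side is convex in $\delta$ and less than $1$ at $\delta=0$ and $\delta=1/2$. Hence $\sigma_2(0)<0$.

\medskip\noindent\textbf{\textit{The case $l\geq3$.}} We shall prove that
\begin{equation}\label{eq:two}
|\arg p_l(-z)|\leq\frac\pi6,\qquad|\sigma_l(z)+1|\leq0.86 .
\end{equation}
This gives $S_l\geq(\sqrt3/2-0.86)|p_l(-z)|$, with $\sqrt3/2>0.866$. The conclusion then follows from the factorization
\[
p_l(-z)=\prod_{k\in\{l-2,\,l,\,l+2\}}\big(k(k+1)+\tau^2-i\tau\big),
\]
which shows that $|p_l(-z)|\geq c(1+l^2+\tau^2)^3$.

Each factor has an argument of modulus at most $1/(2\sqrt{k(k+1)})$. For $l\geq4$ these bounds add up to less than $0.4<\pi/6$. For $l=3$,
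\[
p_3(-z)=720+400\tau^2+41\tau^4+\tau^6-i\tau(444+87\tau^2+3\tau^4).
\]
The inequality of arithmetic and geometric means gives
\[
444\sqrt3\,\tau\leq720+206\tau^2,\qquad87\sqrt3\,\tau^3\leq194\tau^2+30\tau^4,\qquad3\sqrt3\,\tau^5\leq11\tau^4+\tau^6 .
\]
Thus $\sqrt3\,|\Im p_3(-z)|\leq\Re p_3(-z)$, and the first part of \eqref{eq:two} holds.

We turn to $\sigma_l$. Laplace's formula $P_l(\cos\vartheta)=\frac1\pi\int_0^\pi(\cos\vartheta+i\sin\vartheta\cos\psi)^l\d\psi$ shows that $|P_l(\cos\vartheta)|\leq1-\frac12\sin^2\vartheta$ for $l\geq2$. In the first integral of \eqref{eq:sigma} we have $s^2\sin^2\vartheta=(1-s^2)(s^2-\delta^2)/(1+\delta)^2$. So the first term of \eqref{eq:sigma} has modulus at most
\[
\frac23\Big(1+\frac{\delta^2}{1+\delta}\Big)-\frac{2\beta^2(1+3\delta+\delta^2)}{15(1+\delta)^3}\leq\frac23\Big(1+\frac{\delta^2}{1+\delta}\Big)-\frac8{75}\beta^2 .
\]
The second term equals $2\beta^{1+z}J_l$, with $J_l=\int_0^1s^{2+z}P_l(s)\d s$. The classical formula for the moments of Legendre polynomials gives
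\[
J_3=\frac{1+z}{(4+z)(6+z)},\qquad J_4=\frac{z(2+z)}{(3+z)(5+z)(7+z)},\qquad J_{l+2}=\frac{2-l+z}{l+5+z}\,J_l .
\]
With $y=1+\tau^2$ we have $|J_3|^2=y/((y+15)(y+35))\leq(\sqrt{15}+\sqrt{35})^{-2}$. Also $|J_4|\leq\tau/|(5+z)(7+z)|\leq1/12$ and $|J_{l+2}|\leq|J_l|$. Hence $2|J_l|\leq0.205$ for all $l\geq3$, and
\[
|\sigma_l(z)+1|\leq\frac23\Big(1+\frac{\delta^2}{1+\delta}\Big)-\frac8{75}\beta^2+0.205\,\beta .
\]
The right side is convex in $\delta\in[0,1/2]$. It equals $0.765$ at $\delta=0$ and is less than $0.854$ at $\delta=1/2$. This proves \eqref{eq:two} and the lemma.\qed

\end{document}
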